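\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newenvironment{condition}[2]{\par\medskip\noindent\textbf{Condition #1} (#2).\ }{\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\dd}{\mathrm d}
\newcommand{\mle}{\hat\theta}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\be}{\mathbf e}

\title{On the Admissibility of Maximum Likelihood\\ and the Sufficiency of Observed Information}
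\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In exponential families, the maximum likelihood estimator is often generalized Bayes and often admissible. Elsewhere, its admissibility at a fixed sample size has been decided only in special models. We study regular $d$-parameter models under an arbitrary smooth loss and an identifiability condition at infinity. We show that, if maximum likelihood is admissible for infinitely many sample sizes, then, near a generic parameter, the estimate and the observed information determine the likelihood function. In particular, the model is locally a curved exponential family of order at most $d(d+3)/2$, and this bound is attained for every $d$. In every other model, maximum likelihood is inadmissible at all large sample sizes, even when $d=1$. So are posterior modes, bias-corrected estimators, and all continuous Fisher-consistent functionals of the empirical distribution. These results follow from two asymptotic complete class theorems, which identify the first two terms in the expansion of an admissible sequence of estimators. For analytic models on the circle under Kullback--Leibler loss, the necessary condition is also sufficient.
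\end{abstract}

\noindent\emph{MSC:} Primary 62C15, 62C07; secondary 62F10, 62B05.\\
\emph{Keywords:} decision theory, complete class theorems, maximum likelihood, observed information.

\tableofcontents

\section{Introduction}

Since the work of Wald \cite{Wald50}, complete class theorems have asserted that an admissible procedure must be Bayes, provided that the word is understood broadly enough. The classical versions use limits of Bayes procedures or improper priors, and need regularity conditions. Duanmu and Roy \cite{DR} removed these conditions by allowing hyperreal priors, and Duanmu, Roy, and Schrittesser \cite{DRS} went on to characterize admissibility itself in this way. Among the illustrations in \cite{DR} is the maximum likelihood estimator (MLE) of a normal mean, which is Bayes, up to an infinitesimal, under a prior that is flat across the standard reals.

It is natural to ask how far this illustration extends. In which models does the MLE have a Bayesian justification, and in which is it admissible? The general theorems do not say, because they give no control over the prior. It may be discrete, may change arbitrarily with the sample size, and may put nearly all its mass at infinity. Large-sample theory does not say either, because it compares expansions of risk functions, and not the risk functions themselves.

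We show that admissibility of the MLE is exceptional. Suppose that, in a regular $d$-parameter model and under some smooth loss, the MLE is admissible for infinitely many sample sizes. Then, near a generic parameter, \emph{the MLE and the observed information are jointly sufficient}, and the densities have the form
\begin{equation}\label{eq:rank}
f_\theta(x)=f_a(x)\exp\Bigl\{\sum_{i=1}^{r}\eta_i(\theta)\,t_i(x)\Bigr\},\qquad r\le \frac{d(d+3)}2 ,
\end{equation}
where any normalizing constant is counted among the $r$ terms (Theorem~\ref{thm:main}). This is an analogue, for admissibility, of the Darmois--Koopman--Pitman theorem \cite{Koopman}. Fisher \cite{Fisher} proposed the observed information as a way to recover, approximately, what the MLE loses (see also \cite{EH}). For the MLE to be admissible, the recovery has to be exact.

The bound in \eqref{eq:rank} is sharp in every dimension, and on the circle it yields a necessary and sufficient condition. Models that violate it include Fisher's genetic linkage model, the normal correlation model with known variances, and logistic and probit regression with a continuous random design. In these models, no continuous Fisher-consistent functional of the empirical distribution is admissible for large $n$. The inadmissibility is not a consequence of high dimension, of equivariance, or of estimates falling on a boundary.

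Informally, the argument runs as follows. An admissible estimator is nearly Bayes for some prior. If the estimator changes little when one observation is replaced, then the prior is forced to behave, locally, as though it had a continuously differentiable density. The estimator must therefore agree with the Laplace approximation of a Bayes rule, and it must do so on a whole neighborhood of empirical distributions, typical or not. That approximation involves the third derivatives of the log-likelihood. The MLE ignores them, and we show that this is possible only when they are determined by the second derivatives.

\subsection{Overview of the paper}

In Section~\ref{sec:prelim}, we state the regularity conditions and define the estimators under study. In Section~\ref{sec:prior}, we review earlier work. In Section~\ref{sec:local}, we derive from admissibility a system of approximate Bayes equations for a prior on a small ball. In Section~\ref{sec:cc}, we solve these equations asymptotically and obtain two complete class theorems. In Section~\ref{sec:mle}, we apply them to maximum likelihood and prove a converse. In Section~\ref{sec:ex}, we work through examples, and in Section~\ref{sec:rem}, we discuss limitations and open problems. No nonstandard analysis is used in the proofs.

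\section{Preliminaries}\label{sec:prelim}

We observe $z=(z_1,\dots,z_n)$, drawn independently from a Borel probability measure $P_\theta$ on a separable metric space $X$, and we estimate $\theta\in\Theta$. The action space is the measurable space $\Theta$, and the loss $L(\theta,a)\in[0,\infty)$ is measurable in $a$. An \emph{estimator} is a measurable map $X^n\to\Theta$ with finite risk. It is \emph{admissible} if no procedure, randomized or not, has risk that is everywhere as small and somewhere smaller. (Under squared error on a convex set, a dominating procedure can be taken nonrandomized, by Jensen's inequality.)

Our conditions refer to a single point $\theta_0\in\Theta$ and a set $U\subseteq\Theta$ that is identified with an open ball about $\theta_0$ in $\R^d$. We write $P_0$ for $P_{\theta_0}$ and $P_z$ for the empirical distribution of $z$. The letters $c$ and $C$ denote positive constants that do not depend on $n$. For a matrix $A$, we write $A':A=\sum_{jk}A'_{jk}A_{jk}$ when $A'$ is a matrix, and $(M:A)_i=\sum_{jk}M_{ijk}A_{jk}$ when $M$ has three indices.

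\subsection{Regular models}

Given a continuous function $w:X\to[1,\infty)$, let $\cP$ be the set of probability measures $Q$ with $\int w\,\dd Q<\infty$. Give $\cP$ the bounded Lipschitz distance between the finite measures $wQ$. Then $Q_i\to Q$ if and only if $\int g\,\dd Q_i\to\int g\,\dd Q$ for every continuous $g=O(w)$. Balls in $\cP$ are convex, and finitely supported measures are dense.

\begin{condition}{RM}{regular model}
$P_0$ has full support, and every $P_\theta$ has a density $f_\theta$ with respect to $P_0$, with $f_{\theta_0}=1$. On $U$, the functions $\ell_x(\theta)=\log f_\theta(x)$ are finite and smooth, they and their derivatives are jointly continuous in $(x,\theta)$, and $\|\ell_x\|_{C^4(U)}\le w(x)$. The map $\theta\mapsto P_\theta$ is continuous from $U$ into $\cP$, and the Fisher information $-\int\nabla^2\ell_x(\theta_0)\,P_0(\dd x)$ is positive definite.
\end{condition}

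Write $f_\theta(z)=\prod_i f_\theta(z_i)$, and $\ell_Q=\int\ell_x\,Q(\dd x)$, also for signed $Q$. The bound on fourth derivatives makes $Q\mapsto\ell_Q$ continuous from $\cP$ into $C^3(U)$.

\begin{definition}
Let $V$ be the linear span of the functions $\ell_x$, $x\in X$. The \emph{rank} of the model on an open set $W\subseteq U$ is the dimension, modulo constants, of the restriction of $V$ to $W$.
\end{definition}

The rank on $W$ is the least $r$ for which $f_\theta$ has the form \eqref{eq:rank} on $W$. A full exponential family has rank $d+1$. If $\ell_x$ is analytic in $\theta$, the rank does not depend on $W$.

\subsection{Loss and identifiability}

\begin{condition}{SL}{smooth loss}
$L$ is smooth on $U\times U$ and vanishes on the diagonal, and $\nabla_a^2L(\theta_0,\theta_0)$ is positive definite.
\end{condition}

Put $\psi(\theta,a)=\nabla_aL(\theta,a)$ and $G(a)=\nabla_a^2L(a,a)$. Then $\psi(a,a)=0$ and $\nabla_\theta\psi(a,a)=-G(a)$. Near $\theta_0$, define
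\[
\Gamma_{ijk}(a)=\sum_l (G(a)^{-1})_{il}\,\partial_{\theta_j}\partial_{\theta_k}\psi_l(a,a).
\]
Under squared error, $\Gamma=0$.

Admissibility is a global property, and so one global condition is needed (see Section~\ref{sec:rem}). It asks that bounded statistics distinguish $\theta_0$ from distant parameters well enough to point to a better action. Give $[0,1]^{\mathbb N}$ the metric $\dist(\xi,\xi')=\sum_j2^{-j}|\xi_j-\xi_j'|$.

\begin{condition}{ID}{identifiability at infinity}
There are a Borel set $K\subseteq X$ with $P_0(K)>0$ on which $w$ is bounded, a measurable map $S:K\to[0,1]^{\mathbb N}$, and a function $\omega:\Theta\to[1,\infty)$ bounded on $U$, such that the following hold, where $u(\theta)=\E_\theta[S\mid K]$ and $\theta$ ranges over all of $\Theta$.
\begin{enumerate}[nosep]
\item $|L(\theta,a)-L(\theta,a')|\le C\omega(\theta)|a-a'|$ for $a,a'\in U$, and, for each action $b$, $|L(\theta,b)-L(\theta,\theta_0)|\le C_b\,\omega(\theta)$.
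\item If $u(\theta_i)\to u(\theta_0)$, then $\theta_i$ is eventually in $U$ and $\theta_i\to\theta_0$.
\item For each $\xi\ne u(\theta_0)$, there are an action $b$ and $c>0$ such that $L(\theta,\theta_0)-L(\theta,b)\ge c\,\omega(\theta)$ whenever $\dist(u(\theta),\xi)<c$.
\end{enumerate}
Parameters with $P_\theta(K)=0$ are ignored in (2) and (3).
\end{condition}

\begin{lemma}\label{lem:id}
Given (RM), each of the following implies (ID).
\begin{enumerate}[label=(\alph*),nosep]
\item $\Theta$ is a compact metric space, $U$ is open in $\Theta$, $w$ is bounded, and $\theta\mapsto P_\theta$ is weakly continuous and injective. The loss is continuous, vanishes exactly on the diagonal, and is Lipschitz in $a\in U$, uniformly in $\theta$.
\item $\Theta\subseteq\R^d$ and the loss is squared error. For some $K$ as in (ID) and some bounded $S:K\to\R^d$, and for every $s>0$,
\[
c_s=\inf_{|\theta-\theta_0|\ge s}\frac{\langle\theta-\theta_0,\,u(\theta)-u(\theta_0)\rangle}{|\theta-\theta_0|}>0 .
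\]
\end{enumerate}
The inequality in (b) holds if $\Theta$ is convex and $\langle\theta-\theta',u(\theta)-u(\theta')\rangle>0$ for all $\theta\ne\theta'$.
\end{lemma}

\begin{proof}
In case (a), take $K=X$, $\omega=1$, and a sequence $S$ of continuous functions that separates probability measures. Then $u$ is a homeomorphism onto a compact set, which gives (2). In (3), take $b=u^{-1}(\xi)$ if $\xi\in u(\Theta)$. Otherwise (3) is vacuous for small $c$.

In case (b), take $\omega=1+|\theta|$; rescaling $S$ into the cube changes nothing. Parts (1) and (2) are immediate. For (3), put $v=\xi-u(\theta_0)$. By (RM), $u$ is continuous on $U$. Hence there is an $s>0$ such that, whenever $u(\theta)$ is close enough to $\xi$, we have $|\theta-\theta_0|\ge s$ and $\langle\theta-\theta_0,v\rangle\ge\frac12c_s|\theta-\theta_0|$. Now $b=\theta_0+tv$ works for small $t>0$.

For the last claim, monotonicity along rays reduces the infimum to one over a small sphere, on which the ratio is continuous and positive.
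\end{proof}

\emph{Conditions (RM), (SL), and (ID) are assumed from here through Section~\ref{sec:nec}.}

\subsection{Plug-in estimators and maximum likelihood}

\begin{lemma}\label{lem:basic}
There are a closed ball $U_0\subset U$ about $\theta_0$, a neighborhood $\cO_0$ of $P_0$, and points $x_0,\dots,x_d\in X$ with the following properties.
\begin{enumerate}[label=(\alph*),nosep]
\item For $Q\in\cO_0$, we have $\nabla^2\ell_Q\le-cI$ on $U_0$, and the maximizer $\mle(Q)$ of $\ell_Q$ on $U_0$ is an interior point that depends continuously on $Q$. For $\theta,\theta'\in U_0$, we have $0\le\ell_{P_\theta}(\theta)-\ell_{P_\theta}(\theta')\le C|\theta-\theta'|^2$.
\item The map $h=(\ell_{x_i}-\ell_{x_0})_{i=1}^d$ is bi-Lipschitz on $U_0$, and its Jacobian $h'$ and the matrix $G$ are invertible there. With $H=(e^{h_i})_{i=1}^d$,
\begin{equation}\label{eq:mono}
-\bigl\langle\psi(\theta,a),\,h'(\theta_0)^{-1}(H(\theta)-H(a))\bigr\rangle\ge c|\theta-a|^2,\qquad\theta,a\in U_0 .
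\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The difference in (a) is a Kullback--Leibler divergence, so $\ell_{P_\theta}$ is maximal at $\theta$. Part (a) then follows from Taylor's theorem and the continuity of $Q\mapsto\ell_Q$.

From $\nabla\ell_{P_\theta}(\theta)=0$, we get $\nabla\ell_{P_\theta}(\theta_0)=\mathcal I(\theta-\theta_0)+o(|\theta-\theta_0|)$, where $\mathcal I$ is the Fisher information. Hence the vectors $\nabla\ell_x(\theta_0)$ lie in no affine hyperplane, and we can choose $x_0,\dots,x_d$ so that $h'(\theta_0)$ is invertible. As $\theta,a\to\theta_0$, the left side of \eqref{eq:mono} equals $\langle\theta-a,G(\theta_0)(\theta-a)\rangle+o(|\theta-a|^2)$. It suffices to take $U_0$ small.
\end{proof}

For $Q\in\cO_0$, define the observed information and the contracted third derivative by
\[
J(Q)=-\nabla^2\ell_Q(\mle(Q)),\qquad \tau(Q)=\nabla^3\ell_Q(\mle(Q)):J(Q)^{-1}.
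\]

\begin{definition}\label{def:est}
Let $\delta_n:X^n\to\Theta$ be estimators.
\begin{enumerate}[nosep]
\item $(\delta_n)$ is a \emph{plug-in sequence with functional $T$} if $T$ is a continuous map from a neighborhood $\cO$ of $P_0$ into $U$, $T(P_\theta)=\theta$ for $\theta$ near $\theta_0$, and $\delta_n(z)=T(P_z)+o(1)$ uniformly over $P_z\in\cO$. It is \emph{exact} if the $o(1)$ term is zero.
\item $(\delta_n)$ is a \emph{likelihood sequence with correction $B$} if $B$ is a bounded continuous map from a neighborhood $\cO$ of $P_0$ into $\R^d$ and, uniformly over $P_z\in\cO$,
\[
\delta_n(z)=\mle(P_z)+n^{-1}B(P_z)+o(n^{-1}).
\]
\item $(\delta_n)$ is a \emph{modified MLE} if it is a likelihood sequence with $B=J^{-1}p(\mle)+q(\mle)$ for some continuous $p,q:U_0\to\R^d$.
\end{enumerate}
\end{definition}

Nothing is assumed about $\delta_n(z)$ when $P_z\notin\cO$. The consistent root of the likelihood equation is a modified MLE with $p=q=0$. So is the global maximizer, provided that it lies in $U_0$ whenever $P_z$ is near $P_0$. This is automatic for concave log-likelihoods, and we check it in each example. Local posterior modes under smooth priors, and Firth's estimator \cite{Firth}, correspond to $q=0$. The bias correction of Cox and Snell \cite{CS} corresponds to $p=0$. Consistent roots of smooth, unbiased, nondegenerate estimating equations are exact plug-in sequences.

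\section{Prior work}\label{sec:prior}

The most general complete class theorems are nonstandard. Duanmu and Roy \cite{DR} proved that a procedure with finite risk is extended admissible among finite mixtures of nonrandomized procedures exactly when, under some hyperreal prior, no such mixture improves its Bayes risk by more than an infinitesimal. The counterpart for admissibility is as follows.

\begin{theorem}[\cite{DRS}]\label{thm:drs}
In a convex class of procedures with finite risk, a procedure is admissible if and only if its extension has minimal Bayes risk, among extensions of members of the class, under a hyperreal prior that gives positive mass to each standard parameter.
\end{theorem}

Our results show that, for the MLE, such a prior usually does not exist. The proofs need only a simple version of Stein's condition \cite{Stein55}, which we prove as Lemma~\ref{lem:stein}.

Finite-sample results about the MLE have relied on special structure. In exponential families and on finite sample spaces, admissibility has been established by limiting or stepwise Bayes arguments \cite{Karlin,Johnson,Brown81}. Inadmissibility has been derived from high dimension \cite{Stein56,Brown71}, from order restrictions \cite{SS}, and from explicit calculation, as for the binomial variance \cite{BCF}. In location families, one may compare an equivariant estimator with Pitman's. This leads to the characterization of the normal law by admissibility of the sample mean \cite{KLR}, which is the closest precedent for the form of our conclusion.

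For general models, the known results are asymptotic. Ghosh and Sinha \cite{GS} determined when the mean squared error of the MLE can be reduced, to order $n^{-2}$, by adding a term $q(\mle)/n$. Kano \cite{Kano} showed that, in curved exponential families, the bias-adjusted MLE can fail to be fifth-order efficient. Hartigan \cite{Hartigan} studied the prior whose Bayes rule under Kullback--Leibler loss is asymptotically closest to the MLE. He observed that the two estimators coincide in exponential families, and that for $d>1$ there is often no such prior, in which case the MLE is asymptotically inadmissible. Ghosh and Liu \cite{GL} and Okudo and Yano \cite{OY} match the posterior mean with the MLE or a posterior mode up to $o_p(n^{-1})$.

These matching results start from a smooth prior and replace observed derivatives of the log-likelihood by their expectations. In particular, a matching prior always exists locally when $d=1$. We use the same Laplace formula, due to Lindley \cite{Lindley} and Tierney and Kadane \cite{TK}, but we \emph{derive} it from admissibility, with no assumption on the prior, and we show that it must hold for the observed derivatives. We know of no earlier result that decides exact admissibility of the MLE across general regular models.

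\section{Local Bayes equations}\label{sec:local}

We first obtain a prior from admissibility.

\begin{lemma}\label{lem:stein}
Let $\delta$ be admissible and let $E\subseteq X^n$ be measurable. Let $b_1,\dots,b_s:E\to\Theta$ be measurable, with $L(\theta,\delta(z))-L(\theta,b_i(z))$ bounded on $E$ for each $\theta$ and $i$. For every $\varepsilon>0$, there is a finitely supported measure $\pi$ on $\Theta$, with $\pi\{\theta_0\}\ge1$, such that $\int_E\Delta\,\dd P_0^n\le\varepsilon$, where
\[
\Delta(z)=\max_i\Bigl(\int\bigl[L(\theta,\delta(z))-L(\theta,b_i(z))\bigr]f_\theta(z)\,\pi(\dd\theta)\Bigr)^+ .
\]
\end{lemma}

\begin{proof}
The measurable maps $p:E\to[0,1]^s$ with $\sum_i p_i\le1$ form a convex, weak$^*$ compact set in $L^\infty(P_0^n)^s$. Let $g_\theta(p)$ be the reduction in risk obtained by switching from $\delta(z)$ to $b_i(z)$ with probability $p_i(z)$. Each $g_\theta$ is linear and weak$^*$ continuous.

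By admissibility, no $p$ satisfies $g_{\theta_0}(p)\ge\varepsilon$ and $g_\theta(p)\ge0$ for all $\theta$. By compactness, finitely many parameters $\theta_1,\dots,\theta_k$ already exclude this. Strict separation in $\R^{k+1}$ gives $\lambda_0,\dots,\lambda_k\ge0$ with $\sum_j\lambda_jg_{\theta_j}(p)<\lambda_0\varepsilon$ for all $p$. Taking $p=0$ shows that $\lambda_0>0$. Let $\pi$ put mass $\lambda_j/\lambda_0$ at $\theta_j$, and maximize over $p$ pointwise.
\end{proof}

Next we show that a few observations suffice to improve greatly on an action near $\theta_0$ when $\theta$ is far away. The lemma plays the role that exponentially consistent tests play in Schwartz's theorem \cite{Schwartz}.

\begin{lemma}\label{lem:test}
For each closed ball $U'\subset U$ about $\theta_0$, there are a smaller ball $U''$, a finite set of actions $\mathbb A$, and constants $c,C$ with the following property. For every $m$, there are a measurable set $R\subseteq K^m$ and a measurable map $b:R\to\mathbb A$ such that, for all measurable $a:K^m\to U''$ and all $\theta\in\Theta$,
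\[
\int_{R}\bigl[L(\theta,a(y))-L(\theta,b(y))\bigr]P_\theta^m(\dd y)\ \ge\ \omega(\theta)P_\theta(K)^m\bigl(c\,1_{\{\theta\notin U'\}}-Ce^{-cm}\bigr).
\]
\end{lemma}

\begin{proof}
We may assume $P_\theta(K)>0$. By part (2) of (ID), there is an $s>0$ such that $\dist(u(\theta),u(\theta_0))\ge2s$ for $\theta\notin U'$. Cover the compact set $\Xi=\{\xi:\dist(\xi,u(\theta_0))\ge s\}$ by finitely many open balls with centers $\xi_i$ and radii $c_i/2$, where $b_i$ and $c_i$ are given by part (3) at $\xi_i$. Put $c_*=\min(s,\min_ic_i/2)$. By part (1), choose $U''$ so that $|L(\theta,a)-L(\theta,\theta_0)|\le c_*\omega(\theta)$ for $a\in U''$.

Let $\bar S$ be the average of $S$ over $y\in K^m$, let $R=\{\bar S\in\Xi\}$, and let $b=b_i$ for the first ball containing $\bar S$. Apply Hoeffding's inequality to finitely many coordinates of $S$. Under $P_\theta(\cdot\mid K)^m$, the event $\dist(\bar S,u(\theta))<c_*$ has probability at least $1-Ce^{-cm}$, uniformly in $\theta$.

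On this event, if $y\in R$, then $\dist(u(\theta),\xi_i)<c_i$, and the integrand is at least $c_*\omega(\theta)$. Also on this event, $\theta\notin U'$ implies $y\in R$. Off the event, the integrand is at least $-C\omega(\theta)$.
\end{proof}

We now reduce the problem to a finite sample space and a small parameter ball. Let $F=\{x_0,\dots,x_k\}$ be a finite set extending the points of Lemma~\ref{lem:basic}, and let $\cK$ be a compact set of probability measures, each with support exactly $F$. Put $m=\lceil\log^2n\rceil$. Call $N\in\mathbb N^{k+1}$ a \emph{type} if $\sum_jN_j=n-m$ and the measure $Q_N$ giving mass $N_j/(n-m)$ to $x_j$ belongs to $\cK$. The remaining $m$ observations will be used to exclude distant parameters.

\begin{proposition}\label{prop:local}
Let $(\delta_n)$ be a plug-in sequence with functional $T$ on $\cO$. There is a convex open neighborhood $\cO_1\subseteq\cO\cap\cO_0$ of $P_0$ such that the following holds for all $F$ and $\cK\subset\cO_1$ as above.

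For every large $n$ at which $\delta_n$ is admissible, there are a nonzero finite measure $\rho$ on $U_0$, a function $\zeta$ with $\|\zeta\|_{C^4(U_0)}\le Cm$, and a sample $z_N\in X^n$ for each type $N$, with the properties below. Write
\[
\Lambda_N=\sum_jN_j\ell_{x_j}+\zeta,\qquad Z_N=\int e^{\Lambda_N}\dd\rho,\qquad \E_Ng=\frac1{Z_N}\int g\,e^{\Lambda_N}\dd\rho,\qquad\delta_N=\delta_n(z_N).
\]
Then, uniformly in $N$, the distance from $P_{z_N}$ to $Q_N$ tends to zero, $\delta_N\in U_0$, $\|n\ell_{P_{z_N}}-\Lambda_N\|_{C^2(U_0)}\le n^{-2}$, and
\begin{equation}\label{eq:bayes}
\E_N\,\psi(\theta,\delta_N)=O(n^{-2}).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Choice of neighborhoods.} Apply Lemma~\ref{lem:test} to $U_0$, and let $c_0$ be the resulting exponent. Since $w$ is bounded on $K$, there is a $C_1$ such that $|\ell_y(\theta)|\le C_1|\theta-\theta_0|$ for $y\in K$ and $\theta\in U$. Let $U_\eta\subseteq U_0$ be a closed ball about $\theta_0$ whose radius $\eta$ satisfies $2C_1\eta\le c_0/2$, and apply Lemma~\ref{lem:test} to $U_\eta$ as well. Let $U''$ be the smaller of the two balls obtained. Choose $\cO_1$ so that $T$ maps it into the ball with half the radius of $U''$.

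\emph{Choice of prior and samples.} Given $n$, choose a neighborhood $A_j$ of $x_j$, of diameter at most $1/n$, on which $\|\ell_x-\ell_{x_j}\|_{C^2(U_0)}\le n^{-3}$. Given points $x_{j,i}\in A_j$, for $i\le n$, let $x_N\in X^{n-m}$ list the points $x_{j,i}$ with $i\le N_j$. For all such choices and all $y\in K^m$, the empirical distribution of $(x_N,y)$ is uniformly within $o(1)$ of $Q_N$. Hence, for large $n$, all these samples lie in $E=\{z:\delta_n(z)\in U''\}$.

Apply Lemma~\ref{lem:stein} on $E$. As competitors, use the constant actions from the two applications of Lemma~\ref{lem:test}, and the shifts $\delta_n\pm n^{-2}\be_i$, for $i\le d$. Let $\E_y$ denote expectation over $y\sim P_0(\cdot\mid K)^m$, and put $\bar\Delta(x)=\E_y\Delta(x,y)$.

If the $x_{j,i}$ are drawn independently from $P_0(\cdot\mid A_j)$, then each $(x_N,y)$ has a density with respect to $P_0^n$ that is bounded by a number not depending on $\varepsilon$. Taking $\varepsilon$ small enough, we can therefore fix $\pi$ and the points $x_{j,i}$ so that
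\begin{equation}\label{eq:small}
\sum_N\bar\Delta(x_N)\le e^{-c_0m}.
\end{equation}

\emph{Removal of distant parameters.} Fix $x=x_N$, and let $\nu(\dd\theta)=\omega(\theta)f_\theta(x)P_\theta(K)^m\pi(\dd\theta)$. Since $\pi\{\theta_0\}\ge1$, we have $\nu(\Theta)\ge P_0(K)^m$. Take $a(y)=\delta_n(x,y)$ in Lemma~\ref{lem:test}, and integrate the inequality against $f_\theta(x)\pi(\dd\theta)$. The left side becomes at most $P_0(K)^m\bar\Delta(x)$. With \eqref{eq:small}, this gives, for large $n$,
\begin{equation}\label{eq:nu}
\nu(\Theta\setminus U_0)\le Ce^{-c_0m}\nu(\Theta),\qquad \nu(U_\eta)\ge\tfrac12\nu(\Theta).
\end{equation}
Define
\[
I_N(y)=\int_{U_0}f_\theta(x,y)\,\pi(\dd\theta)\ge1,\qquad I_N'(y)=\int_{\Theta\setminus U_0}\omega(\theta)f_\theta(x,y)\,\pi(\dd\theta).
\]
Then $\E_yI_N'=P_0(K)^{-m}\nu(\Theta\setminus U_0)$. For $\theta\in U_\eta$ and $y\in K^m$, we have $f_\theta(y)\ge e^{-C_1\eta m}$ and $P_\theta(K)\le e^{C_1\eta}P_0(K)$. Since $\omega$ is bounded on $U$, it follows that
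\[
I_N(y)\ge c\,e^{-2C_1\eta m}P_0(K)^{-m}\nu(U_\eta).
\]
By \eqref{eq:nu}, $\E_y[I_N'/I_N]\le Ce^{-c_0m/2}$. There are only polynomially many types. So, for large $n$, a single $y\in K^m$ satisfies
\[
I_N'(y)/I_N(y)+\Delta(x_N,y)\le n^{-4}\qquad\text{for all types }N .
\]
Put $z_N=(x_N,y)$ and $\zeta=\sum_i\ell_{y_i}$, and let $\rho$ be the restriction of $\pi$ to $U_0$.

\emph{The Bayes equation.} Compare $\delta_N$ with $\delta_N\pm t\be_i$, where $t=n^{-2}$. Use Taylor's theorem on $U_0$ and part (1) of (ID) outside $U_0$. We obtain
\[
t\,\Bigl|\int_{U_0}\psi_i(\theta,\delta_N)f_\theta(z_N)\,\pi(\dd\theta)\Bigr|\le Ct^2I_N+CtI_N'+\Delta(z_N).
\]
Divide by $tI_N$. By the choice of the $A_j$, we have $f_\theta(z_N)=e^{\Lambda_N(\theta)}(1+O(n^{-2}))$ on $U_0$, and \eqref{eq:bayes} follows. The other assertions hold by construction.
\end{proof}

\section{Asymptotic complete class theorems}\label{sec:cc}

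In this section, limits are taken along the sample sizes at which $\delta_n$ is admissible, and we use the notation of Proposition~\ref{prop:local}. We always take $\cK$ to be a neighborhood, within the simplex on $F$, of the compact set of measures under discussion. Thus $N+v$ is a type whenever $N$ is a type under discussion, $v$ is an integer vector with zero sum, and $|v|=o(n)$. For such $v$, write $\ell_v=\sum_jv_j\ell_{x_j}$. We will repeatedly use the identities
\begin{equation}\label{eq:tilt}
Z_{N+v}/Z_N=\E_Ne^{\ell_v},\qquad \E_{N+v}\,g=\E_N[g\,e^{\ell_v}]\big/\E_Ne^{\ell_v}.
\end{equation}

Although nothing is known about $\rho$, stability of the estimator forces the posterior to concentrate.

\begin{lemma}\label{lem:var}
$\E_N|\theta-\delta_N|^2\le C\bigl(n^{-2}+\max_{1\le i\le d}|\delta_{N+\be_i-\be_0}-\delta_N|\bigr)$.
\end{lemma}

\begin{proof}
Let $s$ be the quantity in parentheses. By \eqref{eq:bayes} at $N+\be_i-\be_0$, by \eqref{eq:tilt}, and because $\psi$ is Lipschitz, $\E_N[\psi(\theta,\delta_N)H_i(\theta)]=O(s)$. Subtracting $H_i(\delta_N)$ times \eqref{eq:bayes} at $N$ gives $\E_N[\psi(\theta,\delta_N)(H_i(\theta)-H_i(\delta_N))]=O(s)$ for every $i$. Now apply \eqref{eq:mono}.
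\end{proof}

\subsection{The first-order term}

\begin{theorem}\label{thm:first}
If a plug-in sequence with functional $T$ is admissible for infinitely many $n$, then $T=\mle$ on a neighborhood of $P_0$.
\end{theorem}

\begin{proof}
We first show that $T$ is cyclically monotone, in the sense of \cite{Rock}: for all $Q_1,\dots,Q_s\in\cO_1$, with indices modulo $s$,
\begin{equation}\label{eq:cyc}
\sum_i\bigl[\ell_{Q_i}(T(Q_{i-1}))-\ell_{Q_i}(T(Q_i))\bigr]\le0 .
\end{equation}
By density and continuity, we may assume that the $Q_i$ have a common finite support $F\supseteq\{x_0,\dots,x_d\}$. Choose types $N^i$ with $Q_{N^i}\to Q_i$. At $N^i$ and at its neighbors, the estimate tends to $T(Q_i)$. By Lemma~\ref{lem:var}, the posterior at $N^i$ converges to the point mass at $T(Q_i)$. Jensen's inequality then gives
\[
\frac1n\log\frac{Z_{N^{i+1}}}{Z_{N^i}}\ge\frac1n\E_{N^i}[\Lambda_{N^{i+1}}-\Lambda_{N^i}]\longrightarrow(\ell_{Q_{i+1}}-\ell_{Q_i})(T(Q_i)).
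\]
The left sides sum to zero, which proves \eqref{eq:cyc}.

Let $U'\subset U_0$ be an open ball about $\theta_0$ on which $P_\theta\in\cO_1$ and $T(P_\theta)=\theta$. Suppose that $Q\in\cO_1$ and $a=T(Q)\in U'$, and let $b\in U'$. Put $a_i=a+i(b-a)/s$, and apply \eqref{eq:cyc} to the cycle $Q,P_{a_0},\dots,P_{a_s}$. By Lemma~\ref{lem:basic}(a),
\[
\ell_Q(b)-\ell_Q(a)\le\sum_{i=1}^s\bigl[\ell_{P_{a_i}}(a_i)-\ell_{P_{a_i}}(a_{i-1})\bigr]\le C|b-a|^2/s .
\]
Letting $s\to\infty$ shows that $a$ is a local maximum of $\ell_Q$. By concavity, $a=\mle(Q)$.
\end{proof}

\subsection{The second-order term}

Now let $(\delta_n)$ be a likelihood sequence with correction $B$. It is in particular a plug-in sequence with $T=\mle$. Let $a_N$ be the maximizer of $\Lambda_N$ on $U_0$, and define
\[
\Phi_N=\log Z_N-\Lambda_N(a_N),\qquad \beta(Q)=B(Q)+\tfrac12\,\Gamma(\mle(Q)):J(Q)^{-1}.
\]

\begin{lemma}\label{lem:laplace}
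Let $Q_N\to Q$, an interior point of $\cK$, and put $a=\mle(Q)$ and $J=J(Q)$. For each fixed integer vector $v$ with zero sum,
\begin{equation}\label{eq:phi}
n(\Phi_{N+v}-\Phi_N)\longrightarrow\langle\nabla\ell_v(a),\beta(Q)\rangle+\tfrac12\,\nabla^2\ell_v(a):J^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
The functions $\Lambda_N/n$ converge to $\ell_Q$ in $C^3(U_0)$ and are uniformly strongly concave. Hence $a_N\to a$ and $J_N=-\nabla^2\Lambda_N(a_N)/n\to J$. By Proposition~\ref{prop:local},
\begin{equation}\label{eq:delta}
\delta_N=a_N+B(Q_N)/n+o(1/n).
\end{equation}
For $|v|=O(\sqrt n)$, Taylor's theorem gives $a_{N+v}-a_N=O(|v|/n)$ and
\begin{equation}\label{eq:max}
\Lambda_{N+v}(a_{N+v})-\Lambda_N(a_N)=\ell_v(a_N)+\frac{\nabla\ell_v(a_N)^\top J_N^{-1}\nabla\ell_v(a_N)}{2n}+O\Bigl(\frac{|v|^3}{n^2}\Bigr).
\end{equation}

\emph{A crude bound.} Neighboring estimates differ by $O(1/n)$, so Lemma~\ref{lem:var} gives $\E_N|\theta-a_N|^2=O(1/n)$. Moreover,
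\[
\psi(\theta,\delta_N)=-G(a_N)(\theta-a_N)+O(|\theta-a_N|^2+1/n),
\]
so \eqref{eq:bayes} gives $\E_N(\theta-a_N)=O(1/n)$. For bounded $v$, it follows that $\log\E_Ne^{\ell_v}=\ell_v(a_N)+O(1/n)$. By \eqref{eq:tilt} and \eqref{eq:max}, $\Phi_{N+v}-\Phi_N=O(1/n)$. These bounds are uniform over types near $Q$. Adding up unit steps, we get
\begin{equation}\label{eq:lip}
\Phi_{N+v}-\Phi_N=O(n^{-1/2})\qquad\text{for }|v|=O(\sqrt n).
\end{equation}

\emph{Posterior normality.} Let $t_n=\sqrt n\,(h(\theta)-h(a_N))$. Given $s\in\R^d$, choose integers $v_i$ with $s_{n,i}=v_i/\sqrt n\to s_i$, and put $v=\sum_{i=1}^dv_i(\be_i-\be_0)$. By \eqref{eq:tilt}, \eqref{eq:max}, and \eqref{eq:lip},
\[
\log\E_Ne^{\langle s_n,t_n\rangle}\longrightarrow\tfrac12\,s^\top h'(a)J^{-1}h'(a)^\top s .
\]
The functions $s\mapsto\log\E_Ne^{\langle s,t_n\rangle}$ are convex and vanish at $0$. The display makes them locally uniformly bounded, hence equi-Lipschitz, and so they converge pointwise. Thus $t_n$ converges to a centered Gaussian vector, with all its moments. Since $h$ is smooth and bi-Lipschitz,
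\begin{equation}\label{eq:mom}
n\,\E_N(\theta-a_N)(\theta-a_N)^\top\to J^{-1},\qquad \E_N|\theta-a_N|^3=O(n^{-3/2}).
\end{equation}

\emph{The refined expansion.} Expand $\psi(\theta,\delta_N)$ about $(a_N,a_N)$, to second order in $\theta$ and first order in $\delta_N$. By \eqref{eq:bayes}, \eqref{eq:delta}, and \eqref{eq:mom}, we obtain $n\,\E_N(\theta-a_N)\to\beta(Q)$. For fixed $v$, a second-order expansion of $e^{\ell_v}$ now yields
\[
n\bigl[\log\E_Ne^{\ell_v}-\ell_v(a_N)\bigr]\longrightarrow\langle\nabla\ell_v,\beta(Q)\rangle+\tfrac12\nabla^2\ell_v:J^{-1}+\tfrac12\nabla\ell_v^\top J^{-1}\nabla\ell_v ,
\]
with the derivatives evaluated at $a$. Subtracting \eqref{eq:max} gives \eqref{eq:phi}.
\end{proof}

\begin{theorem}\label{thm:second}
If a likelihood sequence with correction $B$ is admissible for infinitely many $n$, then there is a $C^1$ function $\varphi$, defined near $\theta_0$, such that, for all $Q$ near $P_0$,
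\begin{equation}\label{eq:star}
B=J^{-1}\bigl(\nabla\varphi(\mle)+\tfrac12\tau\bigr)-\tfrac12\,\Gamma(\mle):J^{-1}.
\end{equation}
Conversely, under squared error, every $C^1$ function $\varphi$ arises in this way from a likelihood sequence that is admissible for all $n$.
\end{theorem}

\begin{proof}
The right side of \eqref{eq:phi} is linear in $v$ and continuous in $Q$, so it defines a one-form $\alpha$. The convergence in Lemma~\ref{lem:laplace} holds along every convergent sequence, and is therefore uniform on compact sets.

Consider a triangle in $\cO_1$ whose vertices have a common finite support $F\supseteq\{x_0,\dots,x_d\}$. Follow its boundary, to within $O(1/n)$, by a closed path of $O(n)$ types with bounded increments. The increments of $\Phi$ along this path sum to zero. The corresponding polygonal paths converge uniformly and have bounded length. Hence the integral of $\alpha$ around the triangle is zero.

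Along a segment $Q_s$ with direction $v$, put $a_s=\mle(Q_s)$. Differentiating the likelihood equation gives $\dot a_s=J^{-1}\nabla\ell_v(a_s)$, and so
\[
\frac{\dd}{\dd s}\,\tfrac12\log\det J(Q_s)=-\tfrac12\nabla^2\ell_v(a_s):J^{-1}-\tfrac12\langle\tau(Q_s),\dot a_s\rangle .
\]
Adding this exact form to $\alpha$ produces the form $\langle\gamma(Q_s),\dot a_s\rangle\,\dd s$, where
\[
\gamma=J\beta-\tfrac12\tau .
\]
Its integral around the triangles above vanishes. By density and continuity, so does its integral around every triangle in the convex set $\cO_1$. Therefore there is a function $\Psi$ on $\cO_1$ such that, along every segment,
\begin{equation}\label{eq:Psi}
\Psi(Q_1)-\Psi(Q_0)=\int_0^1\langle\gamma(Q_s),\dot a_s\rangle\,\dd s .
\end{equation}

The likelihood equation is linear in $Q$. So, if $\mle(Q_0)=\mle(Q_1)$, then $a_s$ is constant and $\Psi(Q_0)=\Psi(Q_1)$. Thus $\Psi=\varphi\circ\mle$ near $P_0$, where $\varphi(b)=\Psi(P_b)$.

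On the segment from $P_b$ to $P_{b'}$, strong concavity gives $a_s-b=O(|b'-b|)$. Since $\nabla\ell_{P_b}(b)=\nabla\ell_{P_{b'}}(b')=0$, it follows that $\dot a_s=O(|b'-b|)$. By \eqref{eq:Psi} and the continuity of $\gamma$,
\[
\varphi(b')-\varphi(b)=\langle\gamma(P_b),b'-b\rangle+o(|b'-b|),
\]
so $\varphi$ is $C^1$. Finally, differentiate $\Psi=\varphi\circ\mle$ along the segment from $Q$ toward the point mass at $x$. We get
\[
\bigl\langle\gamma(Q)-\nabla\varphi(\mle(Q)),\,J(Q)^{-1}\nabla\ell_x(\mle(Q))\bigr\rangle=0\qquad\text{for all }x .
\]
The vectors $\nabla\ell_x(\mle(Q))$ span $\R^d$, by Lemma~\ref{lem:basic}(b). Hence $\gamma=\nabla\varphi(\mle)$, which is \eqref{eq:star}.

For the converse, take the posterior mean under the prior with density proportional to $e^\varphi$ on a small closed ball about $\theta_0$. It is the unique Bayes rule up to $P_0^n$-null sets, and so it is admissible. When $Q=P_z$ is near $P_0$, the posterior density of $t=\sqrt n(\theta-\mle)$ is proportional to
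\[
e^{-t^\top Jt/2}\Bigl\{1+n^{-1/2}\bigl(\langle\nabla\varphi(\mle),t\rangle+\tfrac16\nabla^3\ell_Q(\mle)[t,t,t]\bigr)\Bigr\}+o(n^{-1/2}).
\]
By strong concavity and the uniform continuity of $\nabla\varphi$, the remainder is uniform in $Q$ and has Gaussian tails in $t$. Taking the mean gives \eqref{eq:star}, as in \cite{Lindley,TK}.
\end{proof}

\section{Admissibility of maximum likelihood}\label{sec:mle}

\subsection{Sufficiency of the observed information}\label{sec:nec}

The correction of a modified MLE does not involve third derivatives, whereas \eqref{eq:star} does. When $d>1$, however, \eqref{eq:star} sees only their trace $\tau$. We recover the full tensor by differentiating in the base point, as in the theory of higher fundamental forms \cite{GH}.

\begin{theorem}\label{thm:main}
Suppose that a modified MLE is admissible for infinitely many $n$. Then there is an open set $W$, dense in a neighborhood of $\theta_0$, such that each $a\in W$ has a neighborhood $W_a$ with the following property: every $g\in V$ with $\nabla g(a)=0$ and $\nabla^2g(a)=0$ is constant on $W_a$.

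Consequently, the rank of the model on $W_a$ is at most $d(d+3)/2$, and any two samples with the same maximum likelihood estimate $a$ and the same total observed information have proportional likelihoods on $W_a$.
\end{theorem}

\begin{proof}
Let $V_0\subseteq V$ be the span of the differences $\ell_x-\ell_{x_0}$, so that $V=\R\ell_{x_0}+V_0$. Write
\[
j_ag=(\nabla g(a),\nabla^2g(a)),\qquad j^3_ag=(j_ag,\nabla^3g(a)).
\]
Restrict $a$ to a ball about $\theta_0$ on which $P_a$ lies in the interior of the set where \eqref{eq:star} holds. The dimensions of $j_aV$ and $j_aV_0$ are bounded and lower semicontinuous in $a$. They are therefore locally constant on a dense open set $W$. Fix $a\in W$. For a modified MLE and for $Q$ with $\mle(Q)=a$, equation \eqref{eq:star} reads
\begin{equation}\label{eq:star2}
p(a)+Jq(a)=\nabla\varphi(a)+\tfrac12\tau-\tfrac12J\bigl(\Gamma(a):J^{-1}\bigr).
\end{equation}

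\emph{Step 1: which derivatives occur.} Consider the linear map $\chi\mapsto\int\chi(x)\,j_a^3\ell_x\,P_a(\dd x)$ on bounded functions $\chi$ with $P_a$-mean zero. Its range is contained in $j_a^3V_0$. A linear functional that annihilates the range is $P_a$-almost surely constant on the vectors $j_a^3\ell_x$. By continuity and full support, it is constant on all of them. Thus the range equals $j_a^3V_0$.

Taking $Q=(1+\chi)P_a$, we see that every point of the affine space
\[
\mathcal A=j_a^3\ell_{P_a}+j_a^3V_0=j_a^3\ell_{x_0}+j_a^3V_0
\]
near $j_a^3\ell_{P_a}$ equals $j_a^3\ell_Q$ for some $Q$ near $P_a$. Hence \eqref{eq:star2} holds at each such point whose gradient component is zero.

\emph{Step 2: a trace condition.} Let $g=\lambda\ell_{x_0}+g_0$, with $g_0\in V_0$, satisfy $j_ag=0$, and put $M=\nabla^3g(a)$. We claim that, for every $k\in V_0$ with $\nabla k(a)=0$ and all small $s$,
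\begin{equation}\label{eq:trace}
M:J_s^{-1}=0,\qquad\text{where } J_s=J(P_a)-s\nabla^2k(a).
\end{equation}
Let $\sigma=j_a^3(\ell_{P_a}+sk)$. For small $t$, Step 1 applies to the point $(1-t\lambda)\sigma+t\,j_a^3g$ of $\mathcal A$. At this point, $J=(1-t\lambda)J_s$, and $\tau$ exceeds its value at $t=0$ by
\[
\frac{t}{1-t\lambda}\,M:J_s^{-1}.
\]
If $\lambda=0$, all other terms of \eqref{eq:star2} are constant in $t$. If $\lambda\ne0$, they are affine in $t$, while $t/(1-t\lambda)$ is not. In both cases \eqref{eq:trace} follows.

\emph{Step 3: the whole tensor vanishes.} We first note that $j_bg\in j_bV_0$ for all $b$ near $a$. This is clear if $\lambda=0$. If $\lambda\ne0$, then $j_ag=0$ implies $j_aV=j_aV_0$, and the equality persists near $a$ because $a\in W$.

Choose $k_1,\dots,k_r\in V_0$ such that the $j_ak_l$ form a basis of $j_aV_0$. The $j_bk_l$ form a basis of $j_bV_0$ for $b$ near $a$, so
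\[
j_bg=\sum_lc_l(b)\,j_bk_l ,
\]
with smooth coefficients that vanish at $a$. Differentiate with respect to $b_i$ at $a$. The function $k=\sum_l\partial_ic_l(a)\,k_l\in V_0$ then satisfies $\nabla k(a)=0$ and $\nabla^2k(a)=M_i$, where $M_i$ is the symmetric matrix $(M_{ijj'})_{jj'}$.

Use this $k$ in \eqref{eq:trace}, take the $i$th component, and differentiate at $s=0$. With $J_0=J(P_a)$, we obtain
\[
0=\operatorname{tr}\bigl(M_iJ_0^{-1}M_iJ_0^{-1}\bigr)=\bigl\|J_0^{-1/2}M_iJ_0^{-1/2}\bigr\|_{\mathrm F}^2 .
\]
Hence $M=0$. We have shown that, at every $a\in W$ and for every $g\in V$,
\begin{equation}\label{eq:jet}
j_ag=0\quad\Longrightarrow\quad\nabla^3g(a)=0 .
\end{equation}

\emph{Step 4: integration.} Now choose $k_1,\dots,k_r\in V$ such that the $j_bk_l$ form a basis of $j_bV$ for all $b$ in a ball $W_a\subseteq W$ about $a$. Given $g\in V$, write $j_bg=\sum_lc_l(b)\,j_bk_l$, and put $g^b=g-\sum_lc_l(b)k_l$. Then $j_bg^b=0$, and so $\nabla^3g^b(b)=0$ by \eqref{eq:jet}. Differentiating the expansion of $j_bg$ gives
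\[
\sum_l\partial_ic_l(b)\,j_bk_l=\bigl(\nabla\partial_ig^b(b),\,\nabla^2\partial_ig^b(b)\bigr)=0 .
\]
Thus the coefficients are constant on $W_a$. If $j_ag=0$, they vanish, and $g$ is constant on $W_a$.

The rank bound follows because $j_a$ takes values in a space of dimension $d+d(d+1)/2$. For the last assertion, apply the result to the difference of the two log-likelihoods.
\end{proof}

\begin{corollary}\label{cor:main}
Suppose that the model has rank greater than $d(d+3)/2$ on every nonempty open subset of $U$. Then every modified MLE, and every exact plug-in sequence, is inadmissible for all but finitely many $n$.
\end{corollary}

\begin{proof}
The first claim follows from Theorem~\ref{thm:main}. By Theorem~\ref{thm:first}, an exact plug-in sequence that is admissible infinitely often is a modified MLE with $p=q=0$.
\end{proof}

\subsection{A converse}

When $d=1$, the bound allows only rank two. This includes the one-parameter exponential families. It also includes the curves in two-parameter exponential families along which the normalizing constant does not vary. The next result shows that the second possibility really occurs. Its proof adapts the integration by parts of Diaconis and Ylvisaker \cite{DY}. Here and below, Kullback--Leibler loss means $L(\theta,a)=\int\log(f_\theta/f_a)\,\dd P_\theta$.

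\begin{proposition}\label{prop:level}
Let $t:X\to\R^{d+1}$ be bounded and not $P_0$-almost surely confined to an affine hyperplane. Put $\kappa(\eta)=\log\int e^{\langle\eta,t\rangle}\dd P_0$, and suppose that $\Omega=\{\kappa\le0\}$ is compact with nonempty interior. In the model $f_\eta=e^{\langle\eta,t\rangle}$, $\eta\in\partial\Omega$, under Kullback--Leibler loss, every measurable MLE is proper Bayes and admissible for every $n$.
\end{proposition}

\begin{proof}
The function $\kappa$ is strictly convex, so $\nabla\kappa\ne0$ on $\partial\Omega$. The loss is $L(\eta,a)=\langle\eta-a,\nabla\kappa(\eta)\rangle$. Let $\sigma$ be surface measure, and take the prior proportional to $\sigma(\dd\eta)/|\nabla\kappa(\eta)|$. With $s=\sum_it(z_i)$, the divergence theorem gives
\[
\int_{\partial\Omega}\frac{\nabla\kappa(\eta)}{|\nabla\kappa(\eta)|}\,e^{\langle\eta,s\rangle}\sigma(\dd\eta)=s\int_\Omega e^{\langle\eta,s\rangle}\dd\eta .
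\]
Hence an action $a$ minimizes posterior expected loss exactly when it maximizes the log-likelihood $\langle a,s\rangle$. The prior has full support and all risk functions are continuous, so every Bayes rule is admissible.
\end{proof}

\begin{theorem}\label{thm:circle}
Let $\Theta$ be the circle and let $X$ be compact. Suppose that the model is identifiable and satisfies (RM), and that $\log f_\theta(x)$ is analytic in $\theta\in\Theta$ and, together with its $\theta$-derivatives, jointly continuous. Under Kullback--Leibler loss, the following are equivalent:
\begin{enumerate}[nosep]
\item Some measurable MLE is admissible for infinitely many $n$.
\item Every measurable MLE is admissible for every $n$.
\item $f_\theta(x)=\exp\{\eta_1(\theta)t_1(x)+\eta_2(\theta)t_2(x)\}$ for some functions $\eta_1,\eta_2,t_1,t_2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Condition (SL) holds, and (ID) follows from Lemma~\ref{lem:id}(a). As $Q\to P_0$, $\ell_Q$ converges uniformly on $\Theta$ to a function whose only maximum is at $\theta_0$. So the global MLE is a modified MLE. By Theorem~\ref{thm:main} and analyticity, (1) implies that $V$ has dimension at most two, which is (3). Clearly (2) implies (1).

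Assume (3). We may take $\eta=(\eta_1,\eta_2)$ and $t=(t_1,t_2)$ to be continuous. If $t$ were confined to a line, the model would lie in a one-parameter exponential family, and identifiability would give a continuous injection of the circle into $\R$. Hence $\kappa$ is strictly convex, and $\eta(\Theta)$ is a simple closed curve in the boundary of the convex set $\Omega=\{\kappa\le0\}$, which has nonempty interior. The boundary of a closed planar convex set contains a simple closed curve only if the set is compact and the curve is its whole boundary. Proposition~\ref{prop:level} now gives (2).
\end{proof}

\section{Some examples}\label{sec:ex}

We first show that the bound $d(d+3)/2$ cannot be lowered in any dimension.

\begin{example}[Estimating an axis]
Let $X$ be the unit sphere in $\R^{d+1}$, and let $\Theta$ be the projective space of unit vectors up to sign. For a known $\lambda>0$, let $P_\theta$ have density proportional to $\exp(\lambda\langle\theta,x\rangle^2)$ with respect to the uniform measure. The Kullback--Leibler loss is a positive multiple of $1-\langle\theta,a\rangle^2$, and Lemma~\ref{lem:id}(a) applies. Modulo constants, $V$ is the space of quadratic forms on the sphere, so the rank is exactly $d(d+3)/2$.

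The MLE is a leading eigenvector of $A=\lambda\sum_iz_iz_i^\top$. Under the uniform prior, the posterior density is proportional to $e^{\theta^\top A\theta}$. Work in an eigenbasis of $A$. Changing signs of coordinates shows that the posterior mean of $\theta\theta^\top$ is diagonal. Exchanging two coordinates shows that its entries are ordered as the eigenvalues of $A$. Thus the MLE is Bayes for a prior with full support, and it is admissible for every $n$.
\end{example}

In the remaining examples, the loss is squared error and the log-likelihood is analytic in $\theta$. In each of them, Corollary~\ref{cor:main} shows that the MLE, its modifications, and all exact plug-in sequences are inadmissible for all large $n$.

\begin{example}[Genetic linkage]
Let $\Theta=[0,1]$, and let the four cell probabilities be $(2+\theta,\,1-\theta,\,1-\theta,\,\theta)/4$. Lemma~\ref{lem:id}(a) applies at $\theta_0=1/2$, and the log-likelihood is concave. The functions $\log(2+\theta)$, $\log(1-\theta)$, and $\log\theta$ are independent modulo constants, so the rank is $3$. By contrast, the binomial model has rank $2$, and its MLE is admissible for every $n$ \cite{Johnson}.
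\end{example}

\begin{example}[Binary regression with random design]
Let $\Theta=\R^d$. We observe $(Z,Y)$, where $Z$ has a known law whose support is compact, infinite, and spans $\R^d$. Given $Z$, the response $Y\in\{0,1\}$ has mean $F(\langle\theta,Z\rangle)$, where $F$ is the logistic or normal distribution function. The log-likelihood is concave, and $w$ may be taken constant. With $K=X$ and $S=YZ$, the map $u(\theta)=\E[ZF(\langle\theta,Z\rangle)]$ is strictly monotone, so Lemma~\ref{lem:id}(b) applies.

Some coordinate of $Z$ takes infinitely many values $\lambda$. On the corresponding axis of $\Theta$, the space $V$ contains, up to constants, the functions $s\mapsto\log F(\lambda s)$. Their Taylor coefficients have the form $g_k\lambda^k$, with infinitely many $g_k\ne0$. Distinct monomials are linearly independent on any infinite set, so the rank is infinite. The conclusion holds however the estimator is defined on the samples for which the likelihood has no maximum. It also covers ridge-penalized estimators with a fixed penalty.
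\end{example}

\begin{example}[Normal correlation]
Let $P_\theta$ be bivariate normal with zero means, unit variances, and correlation $\theta\in(-1,1)$. Take $\theta_0=0$ and let $w$ be a multiple of $1+|x|^2$. Let $K$ be the unit disc, and let $S$ indicate that the two coordinates have the same sign. Then $u$ is continuous, $u(\theta)-\frac12$ has the sign of $\theta$, and $u$ tends to $0$ and $1$ at the endpoints. So Lemma~\ref{lem:id}(b) applies.

The log-likelihood $\ell_Q$ depends on $Q$ only through its second moments. For $Q$ near $P_0$, it tends uniformly to $-\infty$ as $\theta\to\pm1$, so the global maximum lies in $U_0$. Modulo constants, $V$ is spanned by $\log(1-\theta^2)$, $1/(1-\theta^2)$, and $\theta/(1-\theta^2)$. The rank is $3$.
\end{example}

\section{Miscellaneous remarks}\label{sec:rem}

\begin{enumerate}[label=(\roman*),wide]

\item Condition (ID) cannot simply be dropped. On three points, let $P_\theta$ be proportional to $(1,e^{\sin\theta},e^{\sin\sqrt2\theta})$, for $\theta\in\R$, and use squared error. This model satisfies (RM) at $\theta_0=0$ and has rank $3$, yet every symmetric estimator $\delta$ is admissible. Indeed, by the Rao--Blackwell theorem it suffices to consider symmetric competitors $\delta+g$. Domination means that $\E_\theta[g(2\delta+g)]\le2\theta\,\E_\theta g$ for all $\theta$. As $\theta\to+\infty$, and also as $\theta\to-\infty$, $P_\theta$ accumulates at every point $P$ of an open subset of the simplex. Hence $\E_Pg=0$ on that set, and $g=0$ by completeness.

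\item The proofs give neither an explicit dominating estimator nor an explicit threshold for $n$. They use samples in a large-deviation neighborhood of $P_0$, and so they give no useful lower bound on the size of the improvement. In particular, nothing here conflicts with the asymptotic efficiency of the MLE.

\item The rank bound is not sufficient in general. The normal location model has rank $d+1$, and its MLE is inadmissible for $d\ge3$ \cite{Stein56}. Equation \eqref{eq:star} with $B=0$ is a finer necessary condition, and it applies to exponential families too. It remains open whether, on a compact manifold of dimension $d\ge2$ under Kullback--Leibler loss, this equation implies admissibility for every $n$, as it does on the circle.

\item We have estimated the whole parameter. When only a component is of interest, the Hessian of the loss is singular, and Lemma~\ref{lem:var} gives no control in the nuisance directions. It would be valuable to have a version of Theorem~\ref{thm:main} for that problem.

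\item In the language of \cite{DR,DRS}, Corollary~\ref{cor:main} says that, for large $n$, none of the priors in Theorem~\ref{thm:drs} makes the MLE Bayes. Theorem~\ref{thm:second} says that, when such priors do justify a likelihood sequence, their local effect to order $1/n$ is that of an ordinary density $e^\varphi$.

\end{enumerate}

\end{document}
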